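# Analytic regularity and exponential convergence of finite elements on every subanalytic domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a coercive second-order elliptic system, with mixed boundary conditions and subanalytic data, on an arbitrary bounded subanalytic open set in $\mathbb R^n$. Curved edges, cracks, cusps, tangencies and singular interfaces are all allowed. We prove that the solution satisfies anisotropic weighted analytic estimates. We deduce that conforming finite elements of fixed degree $p$ attain the rate $N^{-p/n}$ of a smooth problem, and that the $hp$ method converges exponentially. The proof constructs an action of $\mathbb R^n$ on the domain, with finitely many orbits, for which the solution is an analytic vector.

## 1. Introduction

### 1.1. Previous results

Băcuţă, Nistor and Zikatanov [BNZ1] announced the well-posedness of the Dirichlet problem in weighted Sobolev spaces on polyhedra in $\mathbb R^n$. Curvilinear polyhedra, smooth interfaces, and mixed conditions without adjacent Neumann faces were treated in [BMNZ].

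A main purpose of this theory is to recover, on singular domains, the convergence rates that finite elements have for smooth solutions. For $n\ge3$, isotropic weights do not suffice for this; see [BMN]. With $N$ the number of unknowns, the main known results are as follows.

* **Fixed degree.** The rate $N^{-p/n}$ is known on polygons [BKP] and on polyhedra in $\mathbb R^3$ [AN, BNZ2].
* **Analytic theory, $n=2$.** Babuška and Guo [BG] proved weighted analytic regularity and the rate $\exp(-bN^{1/3})$ on curvilinear polygons.
* **Analytic theory, $n=3$.** Costabel, Dauge and Nicaise [CDN] proved anisotropic analytic regularity for homogeneous constant-coefficient systems on straight polyhedra. Schötzau, Schwab and Wihler [SSW, SS] proved the rate $\exp(-bN^{1/5})$ on axiparallel polyhedra.
* **Subanalytic domains.** Valette [V4] proved $W^{1,q}$ estimates for the Dirichlet problem, for some $q>2$, under a hypothesis on tangent cones.

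We prove analytic regularity and both kinds of convergence with no restriction on the dimension or on the type of singularity.

### 1.2. Results

Let $n\ge2$, let $\Omega\subset\mathbb R^n$ be bounded, open and subanalytic, and let $D\subset\partial\Omega$ be closed and subanalytic. For example, $\Omega$ may be any bounded open set described by finitely many polynomial or analytic inequalities.

Functions may be vector valued. Put $Jv=(v,\nabla v)$ and $\|v\|=\|Jv\|_{L^2(\Omega)}$. Let $V$ be the closure in $H^1(\Omega)$ of the functions vanishing near $D$. Let the matrix $A$ and the vector $f$ be bounded functions on $\Omega$ with subanalytic graphs; they need not be continuous. Assume that
$$a(v,w)=\int_\Omega AJv\cdot Jw\qquad\text{satisfies}\qquad a(v,v)\ge c\|v\|^2\quad(v\in V)$$
for some $c>0$. Let $u\in V$ be the solution of
$$a(u,v)=\int_\Omega f\cdot Jv\qquad(v\in V).\tag{1}$$

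We call the data *polyhedral* if $\Omega$ and $D$ are unions of faces of a finite hyperplane arrangement and, on each chamber in $\Omega$, $A$ and $f$ are analytic up to the closure.

For $y\in\mathbb R^n$ put $d_i=\operatorname{dist}(y_i,\mathbb Z)$, $d^\alpha=\prod d_i^{\alpha_i}$ and $d_*=\min d_i$. Let $\partial_0$ denote the identity operator.

**Theorem A.** *There are a box $Q=\prod[0,m_i]$ with $m_i\in\mathbb N$, a continuous subanalytic map $F:Q\to\mathbb R^n$, and a set $\mathcal K$ of open unit lattice cubes in $Q$ with the following properties.*

1. *$F$ maps the cubes $K\in\mathcal K$ by analytic diffeomorphisms onto disjoint subsets of $\Omega$, which cover $\Omega$ up to a null set.*
2. *On these cubes $|DF(y)e|^2\asymp\sum_j\omega_j(y)^2e_j^2$, with bounded positive functions $\omega_j$. Hence, with $\mu_0=\omega_1\cdots\omega_n$ and $\mu_j=\mu_0/\omega_j^2$,*
$$\|v\|^2\asymp\sum_{K\in\mathcal K}\sum_{j=0}^n\int_K|\partial_j(v\circ F)|^2\mu_j\,dy.\tag{2}$$
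3. *There are $\eta>0$ and $C$ such that, for every $\alpha\in\mathbb N_0^n$,*
$$\Big(\sum_{K\in\mathcal K}\sum_{j=0}^n\int_K d_*^{-2\eta}\,\big|d^\alpha\partial^\alpha\partial_j(u\circ F)\big|^2\mu_j\,dy\Big)^{1/2}\le C^{|\alpha|+1}\alpha!.\tag{3}$$

*For polyhedral data, $F$ can be chosen multi-affine on each cube.*

For $L\ge3$, the *geometric partition* of $[0,1]$ has the interior nodes $2^{-l}$ and $1-2^{-l}$, $1\le l\le L$. The *graded partition* further divides $[2^{-l-1},2^{-l}]$ and its mirror image into $\lceil L/l^2\rceil$ equal parts, for $1\le l<L$. Both have $O(L)$ intervals.

Put the $n$-fold product of either partition on each $K\in\mathcal K$. Let $V_{L,p}$ consist of those $v\in V$ for which $v\circ F$ is, on each element, a polynomial of degree at most $p$ in each variable. Let $N=\dim V_{L,p}$, and let $u_{L,p}\in V_{L,p}$ be the Galerkin solution.

**Theorem B.** *For the map $F$ of Theorem A:*

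1. *With the graded partition and any fixed $p\ge1$,*
$$\|u-u_{L,p}\|\le C_pN^{-p/n}.$$
2. *With the geometric partition and $p=L$, there is $b>0$ such that*
$$\|u-u_{L,p}\|\le C\exp(-bN^{1/(2n)}).$$

To my knowledge, both theorems are new already for the Dirichlet Laplacian on general polytopes of dimension $n\ge4$, and on general piecewise analytic domains in $\mathbb R^3$. The meshes require no knowledge of singular exponents. On polytopes they consist of ordinary multilinearly mapped cubes, possibly with collapsed faces.

The generality has a price. We refine toward all faces of the cubes, so the exponent $1/(2n)$ is weaker than the exponent $1/(2n-1)$ in the special cases above. The constants are not explicit, and the elements use the exact geometry.

### 1.3. Method and conventions

Sections 2 and 3 construct the group action. They rest on Valette's Lipschitz geometry, including his device of lifting maps affinely between Lipschitz graphs [V1–V3]. The use of valency to control holomorphic extensions is in the spirit of [RY, BN].

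Section 4 applies the parameter trick, familiar from [An] and from shape holomorphy [CSZ]. Section 5 shows that $u$ can be approximated by Lipschitz functions at polynomial cost. It uses hole filling [Wi] and Lipschitz truncation [AF]. Sections 6 and 7 combine these results.

*Definable* means globally subanalytic. We use cell decomposition, uniform finiteness, the Łojasiewicz inequality, and the following standard facts [DM, V5, YC].

* A continuous definable function on a compact set is Hölder continuous.
* A positive definable function of $\rho>0$ exceeds some power $\rho^M$ for small $\rho$.
* The $\rho$-neighbourhood of a bounded definable set of dimension at most $n-k$ has volume $O(\rho^k)$.
* A bounded continuous function on $\Omega$ that is $C^1$ with bounded gradient off a closed definable set of dimension less than $n$ belongs to $W^{1,\infty}(\Omega)$.

The positive constants $c,C$, the large exponent $M$ and the small exponent $\theta$ may change from line to line.

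## 2. Grids

A *face* of $Q=\prod[0,m_i]$ is a product of sets of the form $\{k\}$ or $(k,k+1)$. Write $y_i=k_i+s_i$, with $k_i\in\mathbb Z$ and $0\le s_i\le1$. The group $\mathbb R^n$ acts on $Q$ by
$$(\varphi_ty)_i=k_i+\frac{e^{t_i}s_i}{1-s_i+e^{t_i}s_i}.$$
Its orbits are the faces.

A function $g$ on $Q$ is *moderate* if it has constant sign ($+$, $-$ or $0$) on each face and
$$|g(\varphi_ty)|\le C|g(y)|\qquad(y\in Q,\ |t|_\infty\le1).$$
Sums, products and minima of nonnegative moderate functions are moderate. The functions $s_i$ and $1-s_i$ are moderate on each closed cube.

We define *grids* $F:Q\to\mathbb R^n$ recursively, starting from a point when $n=0$. Take

* a grid $F':Q'\to\mathbb R^{n-1}$;
* definable Lipschitz functions $\xi_0\le\dots\le\xi_m$ on $\mathbb R^{n-1}$ such that each $w_k\circ F'$ is moderate, where $w_k=\xi_{k+1}-\xi_k$;
* a definable bi-Lipschitz homeomorphism $G$ of $\mathbb R^n$.

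Set $Q=Q'\times[0,m]$ and
$$F(y',k+s)=G\big(x',\xi_k(x')+s\,w_k(x')\big),\qquad x'=F'(y').\tag{4}$$
This map is continuous and definable.

The *widths* of a closed cube $\overline{K'}\times[k,k+1]$ are the widths $\omega_1,\dots,\omega_{n-1}$ of $\overline{K'}$, together with $\omega_n=w_k\circ F'$. Thus $\omega_j$ is continuous and moderate on the closed cube, and depends only on $y_1,\dots,y_{j-1}$.

The coordinate $j$ is *free* at $y$ if $y_j\notin\mathbb Z$ and $\omega_j(y)>0$. This depends only on the face containing $y$. The *rank* of a face is its number of free coordinates.

**Lemma 1.** *Let $F$ be a grid.*

*(a) The fibre of $F$ through $y$ is a box $\prod I_j$. If $j$ is free, then $I_j=\{y_j\}$. Otherwise $I_j$ is a closed interval with integer endpoints, possibly equal, which depends only on the face of $y$. In particular, $\dim F(\sigma)=\operatorname{rank}\sigma$ for each face $\sigma$.*

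*(b) There is a continuous action $\Phi_t$ on $F(Q)$ with $\Phi_t\circ F=F\circ\varphi_t$.*

*(c) Almost everywhere, $|DF(y)e|^2\asymp\sum_j\omega_j(y)^2e_j^2$.*

*Proof.* By (4), a fibre of $F$ is the product of a fibre of $F'$ and a level set of the nondecreasing function
$$k+s\mapsto z=\xi_k(x')+sw_k(x').$$
The set of $k$ with $w_k(x')=0$ depends only on the face of $y'$. This gives (a) by induction.

By (a), $\varphi_t$ maps fibres onto fibres. Since $Q$ is compact, (b) follows.

The $\xi_k$ are Lipschitz, so $dz(e)=\omega_ne_n+O(|DF'e'|)$. As $G$ is bi-Lipschitz, $|DFe|\asymp|DF'e'|+\omega_n|e_n|$. This gives (c). ∎

## 3. Grids adapted to the data

For $0<r\le\frac12$, let $P_r=\{\lambda\in\mathbb C^n:|\lambda-\mathbf 1|_\infty<r\}$, where $\mathbf 1=(1,\dots,1)$. A function $g$ on $Q$ is *orbit-holomorphic* if, for some $r$, there is a definable function $\hat g$ on $Q\times P_r$, holomorphic in $\lambda$, with
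$$\hat g(y,\lambda)=g(\varphi_{\log\lambda}\,y)\qquad\text{for real }\lambda.$$
Such a function is real analytic on every face.

**Lemma 2.** *For a definable family of holomorphic functions on $P_r$, there is $C$ such that every member $g$ satisfies*
$$\sup_{P_{r/2}}|g|\le C\sup_{P_{r/2}\cap\mathbb R^n}|g|.$$

*Proof.* Consider the functions $\zeta\mapsto g(\mathbf 1+\zeta(\lambda-\mathbf 1))$ on the unit disc, for $\lambda\in P_r$. By uniform finiteness there is $m$ such that each is constant or at most $m$-valent.

Cartwright's theorem [Ha, Theorem 2.3] bounds an $m$-valent function $\sum a_k\zeta^k$ by $C_m\max_{k\le m}|a_k|\,(1-|\zeta|)^{-2m}$. With Cauchy's estimates, this gives
$$\sup_{P_{3r/4}}|g|\le C\sup_{P_{r/2}}|g|.$$

Normalize the nonzero members by $\sup_{P_{r/2}}|g|=1$. They then form a normal family on $P_{3r/4}$, all of whose limits are nonzero. No such limit vanishes identically on $P_{r/2}\cap\mathbb R^n$, and the claim follows. ∎

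By Lemma 2 and the Schwarz lemma, a moderate orbit-holomorphic function satisfies
$$|\hat g(y,\lambda)-g(y)|\le C|\lambda-\mathbf 1|\,|g(y)|\qquad(\lambda\in P_{r/2}).\tag{5}$$

We need three structure theorems.

**(S1)** [DMM, Corollary 2.15]. Every definable function on $\mathbb R^n$ agrees at each point with one of finitely many *terms*. Terms are built from coordinates and constants by sums, products, inverses, roots and restricted analytic functions. The last are functions analytic near $[-1,1]^k$ and set to zero outside that cube. By convention, $0^{-1}$ and roots of negative numbers are zero.

**(S2)** [V3, Proposition 2.2.1]. A nonnegative definable function on $\mathbb R^n$ is comparable, on each piece of a finite definable partition, to a product of rational powers of distances to definable sets.

**(S3)** [V1, V2]. Let $Z\subset\mathbb R^n$ be definable with empty interior. There are a definable bi-Lipschitz homeomorphism $G$ of $\mathbb R^n$ and definable Lipschitz functions $\xi_1\le\dots\le\xi_{m-1}$ on $\mathbb R^{n-1}$ whose graphs cover $G^{-1}(Z)$. Moreover, $z\mapsto G(x',z)$ is affine on each interval of $\mathbb R\setminus\{\xi_k(x')\}_k$.

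We recall how (S3), including its last assertion, follows from Valette's theorem on the existence of *regular systems of hypersurfaces*. That theorem gives definable hypersurfaces $H_k$ covering $Z$, and unit vectors $\lambda_k$, with two properties:

* $H_k$ and $H_{k+1}$ are ordered entire Lipschitz graphs in the direction $\lambda_k$;
* the region below $H_{k+1}$ is the same for $\lambda_k$ and for $\lambda_{k+1}$.

Let $q_1:\mathbb R^{n-1}\to H_1$ be the graph parametrization. Define $w_k\ge0$ and $q_{k+1}$ by $q_{k+1}=q_k+w_k\lambda_k\in H_{k+1}$. Each $q_k$ is bi-Lipschitz onto $H_k$. Put $\xi_k=\sum_{i<k}w_i$ and
$$G(x',z)=q_k(x')+(z-\xi_k(x'))\lambda_k\qquad(\xi_k\le z\le\xi_{k+1}),$$
and prolong the first and last formulas to infinity. This is a bijection, bi-Lipschitz on each of finitely many closed bands, and hence bi-Lipschitz.

**Proposition 3.** *Given a bounded set and a finite family $\mathcal G$ of definable functions on $\mathbb R^n$, there is a grid $F$ whose image contains the set and for which every $g\circ F$, $g\in\mathcal G$, is moderate and orbit-holomorphic.*

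*Proof.* We use induction on $n$. The case $n=0$ is trivial.

*Step 1: reduction to distances.* Apply (S1) to each $g\in\mathcal G$. Let $\mathcal G^*$ consist of

* $\mathcal G$, and all subterms of the terms $T$ obtained;
* the indicator functions of the sets $\{g=T\}$;
* the indicator function of $\{\max|T_i|\le1\}$, for every restricted analytic subterm $h(T_1,\dots,T_k)$.

Every definable set is a Boolean combination of closed definable sets. So (S2) gives finitely many nonempty closed definable sets $W$ with the following property. On each atom of the Boolean algebra they generate, every member of $\mathcal G^*$ has constant sign. If it is nonzero there, its modulus is comparable to a product of powers of those $\operatorname{dist}(\cdot,W)$ that do not vanish there.

Consequently all members of $\mathcal G^*$ pull back to moderate functions as soon as all the functions $\operatorname{dist}(F,W)$ are moderate.

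*Step 2: construction.* Apply (S3) to the union of the boundaries $\partial W$. Add functions $\xi_0=\xi_1-C$ and $\xi_m=\xi_{m-1}+C$, so that the $G$-preimage of the given bounded set lies between their graphs. Put
$$q_k(x')=G(x',\xi_k(x')),\qquad W_k=q_k^{-1}(W),\qquad W_k'=\Big(\frac{q_k+q_{k+1}}2\Big)^{-1}(W).$$

Apply the induction hypothesis to the projection of that preimage and to the following functions: the $w_k$, the components of the $q_k$, the indicators of all $W_k$ and $W_k'$, and the distances to the nonempty $W_k$. With the resulting $F'$, formula (4) defines a grid. Since $G$ is affine on the vertical segments,
$$F(y',k+s)=(1-s)\,q_k(F'y')+s\,q_{k+1}(F'y').\tag{6}$$

If $w_k(x')>0$, the open segment from $q_k(x')$ to $q_{k+1}(x')$ misses $\partial W$. So it lies in $W$ when its midpoint does, and is disjoint from $W$ otherwise. It follows that $F^{-1}(W)$ is a union of faces.

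For $x=G(x',z)\notin W$, a nearest point of $W$ belongs to $\partial W$. As $G$ is bi-Lipschitz and the $\xi_k$ are Lipschitz,
$$\operatorname{dist}(x,W)\asymp\min_{k:\,W_k\ne\emptyset}\big(|z-\xi_k(x')|+\operatorname{dist}(x',W_k)\big).$$
When $z=\xi_l+sw_l$, the number $|z-\xi_k|$ is the sum of some of the $w_i$ and one of $sw_l$, $(1-s)w_l$. Hence $\operatorname{dist}(F,W)$ is moderate.

*Step 3: holomorphy.* We show by induction on terms that $T\circ F$ is orbit-holomorphic for every subterm $T$. For coordinates this follows from (6). Sums and products are immediate.

For inverses and roots, recall that $T\circ F$ has constant sign on each orbit. Where it is nonzero, (5) shows that the ratio of its extension to its value stays within $\frac12$ of $1$ on a smaller polydisc, independent of $y$. Inverses and principal roots therefore extend definably and holomorphically.

For $h(T_1,\dots,T_k)$, the argument either stays outside $[-1,1]^k$ on a whole orbit or stays inside. In the first case the extension is zero. In the second, (5) keeps the extended argument, on a smaller polydisc, in a compact complex neighbourhood of the cube on which $h$ is holomorphic and definable.

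Finally, each $g\circ F$ agrees on each face with one of the functions $T\circ F$. ∎

Extend $A$ and $f$ by zero. Call a grid *adapted* if

* $\overline\Omega\subset F(Q)$;
* $F^{-1}(\Omega)$ and $F^{-1}(D)$ are unions of faces;
* the components of $F$, $A\circ F$ and $f\circ F$ are orbit-holomorphic.

Adapted grids exist by Proposition 3, applied to the coordinates, the entries of $A$ and $f$, and the indicators of $\Omega$ and $D$.

**Polyhedral data.** Here there is an elementary construction of a grid that is multi-affine on cubes and maps each face into a face of the arrangement. Choose a linear $G$ so that all hyperplanes become graphs of affine functions $\ell_i$. Add a large positive and a large negative constant to the list $(\ell_i)$. Let the $\xi_k$ be the pointwise increasing rearrangement of the $\ell_i$. Construct $F'$ recursively for the arrangement of the hyperplanes $\{\ell_i=\ell_j\}$.

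Then $\xi_k\circ F'$ and $F$ are multi-affine on closed cubes. The widths are moderate, because a nonnegative multi-affine function is a nonnegative combination of products of the $s_i$ and $1-s_i$. The extension $\hat F$ is rational in $\lambda$, and $\hat F-F=O(|\lambda-\mathbf 1|)$ uniformly. Set $A$ and $f$ to zero on the hyperplanes, which does not change (1). On the chambers, their analytic extensions can be composed with $\hat F$. So this grid is adapted.

From now on we fix an adapted grid. Let $\mathcal K$ be the set of cubes of rank $n$ in $F^{-1}(\Omega)$. Lemma 1 gives parts 1 and 2 of Theorem A. The equivalence (2) comes from a pointwise comparison, so it also holds on subsets.

## 4. The solution is an analytic vector

Let $|t|_\infty\le1$. The matrix $D\varphi_t$ is diagonal with entries comparable to $1$, and the widths are moderate. By Lemma 1(c), $D\Phi_t$ is uniformly bounded on the sets $F(K)$, $K\in\mathcal K$.

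Thus $\Phi_t$ and its inverse $\Phi_{-t}$ are homeomorphisms of $\Omega$ that are uniformly bounded in $W^{1,\infty}(\Omega)$. They extend to homeomorphisms of $\overline\Omega$ preserving $D$. Consequently the maps $v\mapsto v\circ\Phi_t$ are uniformly bounded automorphisms of $V$ and of $W^{1,\infty}(\Omega)$.

**Proposition 4.** *The map $U(t)=u\circ\Phi_t$ extends holomorphically to a neighbourhood of $0$ in $\mathbb C^n$, with values in the complexification of $V$.*

*Proof.* For $y\in K\in\mathcal K$, let $E(y,\lambda)$ be the matrix with columns $\lambda_j\partial_{\lambda_j}\hat F(y,\lambda)$. Differentiating $\Phi_t(F(\varphi_\tau y))=F(\varphi_{t+\tau}y)$ at $\tau=0$ gives
$$D\Phi_t(F(y))=E(y,\lambda)E(y,\mathbf 1)^{-1},\qquad\lambda_i=e^{t_i}.$$
The right side is a definable family of holomorphic functions of $\lambda$, uniformly bounded for real $\lambda$. By Lemma 2 it is uniformly bounded on a fixed complex polydisc. By Cauchy's estimates, $t\mapsto D\Phi_t$ extends holomorphically with values in $L^\infty(\Omega)$.

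The same argument applies to $A\circ\Phi_t$ and $f\circ\Phi_t$. Since $D\Phi_0$ is the identity, $(D\Phi_t)^{-1}$ is also holomorphic near $0$.

Put $J_tv=(v,\nabla v\,(D\Phi_t)^{-1})$. For small real $t$, changing variables in (1) gives
$$\int_\Omega(A\circ\Phi_t)J_tU(t)\cdot J_tv\,\det D\Phi_t=\int_\Omega(f\circ\Phi_t)\cdot J_tv\,\det D\Phi_t\qquad(v\in V).$$
This reads $\mathcal L_tU(t)=\ell_t$, where $\mathcal L_t:V\to V'$ and $\ell_t\in V'$ extend holomorphically in norm. By coercivity $\mathcal L_0$ is invertible. So $\mathcal L_t^{-1}\ell_t$ is the required extension. ∎

## 5. Lipschitz approximation at polynomial cost

This section does not use the grid. For a compact set $S$ put $\rho_S=\min(1,\operatorname{dist}(\cdot,S))$, with $\rho_\emptyset=1$. Sets of negative dimension are empty.

**Proposition 5.** *Let $S$ be compact and definable with $\dim S\le n-3$. There is $M$ such that, for every small $\varepsilon>0$, some $w\in V\cap W^{1,\infty}(\Omega)$ satisfies*
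$$\|u-w\|\le\varepsilon,\qquad\|w\|_{W^{1,\infty}}\le\varepsilon^{-M},\qquad w=0\ \text{ where }\rho_S<\varepsilon^M.$$

Singularities of codimension at least three will be cut off. Only those of codimension one and two need to be examined.

### 5.1. Two elementary lemmas

Multiplication by a scalar function in $W^{1,\infty}(\Omega)$ preserves $V$.

**Lemma 6.** *Let $Z$ be compact and definable with $\dim Z\le n-2$. If $v\in W^{1,\infty}(\Omega)$ tends to zero at every point of $D\setminus Z$, then $v\in V$.*

*Proof.* The volume bound for neighbourhoods of $Z$ gives logarithmic cutoffs $\chi_k$, equal to $1$ near $Z$, with $\chi_k\to0$ in $H^1$. Then $(1-\chi_k)v\to v$ in $H^1$, so we may assume that $v$ tends to zero on all of $D$. The componentwise truncations $\operatorname{sgn}(v_i)(|v_i|-\varepsilon)_+$ then vanish near $D$ and converge to $v$. ∎

**Lemma 7.** *Suppose that $w\in H^1(\Omega)$, $g\in L^2(\Omega)$, and $a(w,v)=\int g\cdot Jv$ for all $v\in V$. If $\chi\in W^{1,\infty}(\Omega)$ and $\chi w\in V$, then*
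$$\|\chi w\|\le C\big(\|\chi g\|_{L^2}+\|w\otimes\nabla\chi\|_{L^2}\big).$$

*Proof.* Put $e=(0,w\otimes\nabla\chi)$. Testing with $\chi^2w$ gives
$$\int A\big(J(\chi w)-e\big)\cdot\big(J(\chi w)+e\big)=\int\chi g\cdot\big(J(\chi w)+e\big).$$
Now use coercivity and Young's inequality. ∎

### 5.2. Local models

A *model* is $\mathbb R^n$, a half-space, or a possibly cuspidal wedge
$$\{(r,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{n-2}:\ r>0,\ 0<y<h(r)\},\qquad h(r)=\min(\kappa r^\beta,4\pi r),$$
where $\kappa>0$ and $\beta\ge1$. Its *sides* are the boundary of the half-space, or the two closed boundary pieces $y=0$ and $y=h(r)$. Balls in a model are Euclidean balls centred in its closure and intersected with its closure. We write $\langle g\rangle_B$ for the mean of $g$ over $B$.

**Lemma 8.** *Lebesgue measure on a model is doubling, and for a ball $B$ of radius $R$,*
$$\big\langle|v-\langle v\rangle_B|\big\rangle_B\le CR\langle|\nabla v|\rangle_{CB}.$$
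*If $v$ has zero trace on a side meeting $B$, then also $\langle|v|\rangle_B\le CR\langle|\nabla v|\rangle_{CB}$. The constants depend only on $n$ and $\beta$.*

*Proof.* Only the wedge needs discussion. The function $h$ is increasing and $4\pi\beta$-Lipschitz, and $h(2r)\le2^\beta h(r)$. A ball centred at $(r,y,z)$ has measure
$$|B|\asymp R^{n-1}\min\big(R,h(r+R)\big),\tag{7}$$
which gives doubling.

Use the coordinates $(r,\sigma,z)$, where $\sigma=y/h(r)$. Then $B$ lies in a product of intervals contained in $CB$, with sides $O(R)$ in $r$ and $z$, and $O(R/h(r+R))$ in $\sigma$. Indeed, if $r<2R$ we take the full interval $0<\sigma<1$. If $r\ge2R$, then $h\asymp h(r)$ on $B$, so $\sigma$ varies by $O(R/h(r))$.

On this product, each side length times the corresponding partial derivative of $v$ is at most $CR|\nabla v|$. The measure is the product $h(r)\,dr\,d\sigma\,dz$. Each factor satisfies the $L^1$ Poincaré inequality with constant at most twice its length. For the first factor this follows from $\int_{r_1}^rh\le(r-r_1)h(r)$.

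Applying these inequalities one variable at a time proves the first estimate. Integration in $\sigma$ from the side proves the second. ∎

**Lemma 9.** *There are a compact definable set $S_0$ with $\dim S_0\le n-3$ and an exponent $M_0\ge1$ with the following property. Let $\rho$ be small and $\varrho=\rho^{M_0}$. If $x\in\overline\Omega$ and $\rho_{S_0}(x)\ge\rho$, then $B(x,\varrho)$ lies in an open set $O$ such that:*

1. *$O\cap\Omega$ has boundedly many components $\Sigma$. Each is diffeomorphic to an open part of a model, with uniform bounds on the derivatives of the chart and its inverse. For the model $\mathbb R^n$, we may first have to fill in a submanifold of codimension two.*
2. *The image of $\Sigma\cap B(x,\varrho/2)$ is at distance at least $\varrho/2$ from the part of the model outside the chart.*
3. *Within the chart, each side corresponds either to a subset of $D$ (a Dirichlet side) or to a set meeting $D$ only along the edge $r=0$.*
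4. *The exponents $\beta$ belong to a fixed finite set, and $\kappa\ge\varrho$.*

*Proof.* Up to a set of dimension at most $n-3$, the boundary $\partial\Omega$ is a finite union of graphs of dimensions $n-1$ and $n-2$. These are graphs of definable analytic maps with bounded derivatives, over open subsets of coordinate subspaces. We can arrange that each graph of dimension $n-1$ is open in $\partial\Omega$ and is either contained in $D$ or disjoint from it.

We define a family of *good neighbourhoods*. At interior points take balls in $\Omega$. On a graph of dimension $n-1$, flatten the graph by a shear and take cylinders that meet $\partial\Omega$ only in that graph.

Near a graph $E=\{(z,e(z))\}$ of dimension $n-2$, use the coordinates
$$(z,r,\vartheta)\mapsto\big(z,\ e(z)+r(\cos\vartheta,\sin\vartheta)\big).$$
Apply cell decomposition in this order of variables. Off a nowhere dense definable set of $z$, and for small $r>0$, the boundary consists of finitely many analytic sheets $\vartheta=\vartheta_i(r,z)$. Each is contained in $D$ or disjoint from it. Order them as $\vartheta_1<\dots<\vartheta_k<\vartheta_{k+1}:=\vartheta_1+2\pi$.

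By Puiseux's theorem with parameters [Pa], off a further nowhere dense definable set of $z$, the $\vartheta_i$ are analytic in $(r^{1/m},z)$ up to $r=0$, for some $m$. Remove also the zeros of the leading coefficients of the differences $\vartheta_{i+1}-\vartheta_i$. Every remaining point of $E$ then has a neighbourhood $O=\{|z-z_0|<r_0,\ r<r_0\}$ in which $\partial\Omega$ consists of $E$ and these sheets, and
$$r|\nabla_{r,z}\vartheta_i|\le1,\qquad\tfrac12\kappa_ir^{\beta_i}\le r(\vartheta_{i+1}-\vartheta_i)\le2\kappa_ir^{\beta_i}.\tag{8}$$
Here the $\kappa_i$ are positive constants, and the $\beta_i\ge1$ come from a fixed finite set. Call all such $O$ good.

If there are no sheets, then $O\cap\Omega=O\setminus E$, and $E$ is removable for $H^1$. Otherwise the components are sectors between consecutive sheets. On such a sector put
$$\sigma=\frac{\vartheta-\vartheta_i}{\vartheta_{i+1}-\vartheta_i},\qquad y=\kappa_ir^{\beta_i}\sigma.$$
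By (8), $\kappa_ir^{\beta_i}\le4\pi r$. Also by (8), the Euclidean metrics of the sector and of the wedge are both uniformly comparable to
$$dr^2+|dz|^2+\kappa_i^2r^{2\beta_i}d\sigma^2.$$
This gives properties 1 and 3. Property 2 follows from the inclusion $B(x,\varrho)\subset O$, by considering the projection to $z$ and the slices $z=\text{const}$.

Let $S_0$ be the closure of all the discarded sets. The good neighbourhoods, with their constants $\kappa_i$, form a definable family covering $\overline\Omega\setminus S_0$. Fix $\rho>0$. By compactness, for small $\varrho$ every ball $B(x,\varrho)$ with $x\in\overline\Omega$ and $\rho_{S_0}(x)\ge\rho$ lies in a good neighbourhood with all $\kappa_i\ge\varrho$. The supremum of these $\varrho\le1$ is a positive definable function of $\rho$. It therefore exceeds some power $\rho^{M_0}$ for small $\rho$. ∎

**Lemma 10.** *There are $q>2$ and $M$ such that, for all $x$ and $\rho$ as in Lemma 9,*
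$$\|Ju\|_{L^q(\Omega\cap B(x,\varrho/2))}\le\rho^{-M}.$$

*Proof.* Work in one chart. Let $B$ be a ball of radius $R\le1$ such that a large fixed multiple $CB$ lies in the chart. Put $b=0$ if $3B$ meets a Dirichlet side, and $b=\langle u\rangle_{2B}$ otherwise.

Take a standard cutoff $\chi$ between $B$ and $2B$, transfer it to $\Sigma$, and extend it by zero. Then $\chi u\in V$, and $\chi b\in V$ by Lemma 6. Lemma 7, with $w=u-b$ and $g=f-AJb$, gives
$$\langle|\nabla u|^2\rangle_B\le CR^{-2}\langle|u-b|^2\rangle_{2B}+C(1+|b|^2).$$

Lemma 8 and the Sobolev–Poincaré inequality on doubling spaces [HK, Theorem 5.1] give
$$\langle|u-b|^2\rangle_{2B}^{1/2}\le CR\langle|\nabla u|^{q_0}\rangle_{CB}^{1/q_0}$$
for a fixed $q_0\in(1,2)$. Thus $H=1+|Ju|$ satisfies the weak reverse Hölder inequality
$$\langle H^2\rangle_B^{1/2}\le C\langle H^{q_0}\rangle_{CB}^{1/q_0}.$$

The local Gehring lemma on doubling spaces ([ZG, Theorem 3.3]; see also [ABES]) yields
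$$\langle H^q\rangle_B^{1/q}\le C\langle H^2\rangle_{CB}^{1/2}$$
for balls well inside the chart. Here $q>2$ and $C$ depend only on the preceding uniform constants.

Apply this to $O(\varrho^{-n})$ balls of radius $c\varrho$ covering the image of $\Sigma\cap B(x,\varrho/2)$. By (7) and $\kappa\ge\varrho$, their measures are bounded below by a fixed power of $\rho$. ∎

### 5.3. Proof of Proposition 5

We may assume that $S\supset S_0$.

*Step 1: truncation in height.* Let $\psi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\Lambda\ge1$ put
$$u_\Lambda=\psi(|u|/\Lambda)u\in V,\qquad\mathcal E(\Lambda)=\int_{|u|>\Lambda}|Ju|^2.$$
We have $|Ju_\Lambda|\le C|Ju|$ and $|\{|u|>\Lambda\}|\le C\Lambda^{-2}$.

Test (1) with $u-u_\Lambda$. The integrand of $a(u_\Lambda,u-u_\Lambda)$ vanishes outside $\{\Lambda<|u|\le2\Lambda\}$. Hence
$$\mathcal E(2\Lambda)\le\|u-u_\Lambda\|^2\le C\big(\mathcal E(\Lambda)-\mathcal E(2\Lambda)\big)+C\Lambda^{-2}.$$
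So $\mathcal E(2\Lambda)\le\frac C{C+1}\mathcal E(\Lambda)+\Lambda^{-2}$. Iteration gives $\|u-u_\Lambda\|\le C\Lambda^{-\theta}$.

*Step 2: cutting off $S$.* Let $0\le\chi\le1$, with $\chi=1$ where $\rho_S\le2\rho$, $\chi=0$ where $\rho_S\ge3\rho$, and $|\nabla\chi|\le1/\rho$. Its support has volume $O(\rho^3)$. Lemma 7, with $w=u_\Lambda$ and $g=f-AJ(u-u_\Lambda)$, gives
$$\|\chi u_\Lambda\|\le C\big(\rho^{3/2}+\Lambda^{-\theta}+\Lambda\rho^{1/2}\big).$$
Take $\Lambda=\rho^{-1/4}$. Then $u'=(1-\chi)u_\Lambda$ satisfies $\|u-u'\|\le C\rho^\theta$.

*Step 3: Lipschitz truncation.* Cover $\{x\in\overline\Omega:\rho_S(x)\ge2\rho\}$ by $O(\varrho^{-n})$ balls $B(x_i,\varrho/4)$ centred in this set. Take a partition of unity $\zeta_i$ on it, with supports in $B(x_i,\varrho/3)$ and gradients $O(1/\varrho)$.

Let $v$ be the restriction of $\zeta_iu'$ to one component $\Sigma$, transferred to its model and extended by zero. It has zero trace on the union $\Gamma$ of the Dirichlet sides. Let $H$ be the maximal function of $|v|+|\nabla v|$ on the model. By Lemma 10 and the maximal theorem, $\|H\|_{L^q}\le\rho^{-M}$.

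Summing the inequalities of Lemma 8 over dyadic balls, as in [HK, Theorem 3.2], gives at Lebesgue points
$$|v(x)-v(x')|\le C|x-x'|\big(H(x)+H(x')\big),\qquad|v(x)|\le CH(x)\min\big(1,\operatorname{dist}(x,\Gamma)\big).$$
By McShane extension and truncation, there is a function bounded by $C\lambda$, with Lipschitz constant $C\lambda$, which vanishes on $\Gamma$ and equals $v$ almost everywhere on $\{H\le\lambda\}$.

Transfer it back to $\Sigma$. Multiply it by a cutoff supported in $B(x_i,\varrho/2)$ and equal to $1$ on $B(x_i,\varrho/3)$, and extend by zero. The result $v_\lambda$ belongs to $V$ by Lemma 6. It satisfies
$$\|v_\lambda\|_{W^{1,\infty}}\le C\lambda/\varrho,\qquad\|v-v_\lambda\|^2\le C\varrho^{-2}\int_{H>\lambda}H^2\le\rho^{-M}\lambda^{2-q}.$$

Sum over all $i$ and $\Sigma$, taking $\lambda$ to be a sufficiently large fixed power of $1/\rho$. The sum $w$ satisfies $\|u-w\|\le C\rho^\theta$ and $\|w\|_{W^{1,\infty}}\le\rho^{-M}$, and it vanishes where $\rho_S<\rho$. Finally take $\rho$ to be a suitable power of $\varepsilon$. ∎

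## 6. Proof of the analytic estimate

Write $\tilde v=v\circ F$. Call $v\in V$ a *smooth vector* if $t\mapsto v\circ\Phi_t$ is smooth with values in $V$. In that case put
$$X^\gamma v=\partial_t^\gamma(v\circ\Phi_t)|_{t=0}.$$
On each cube, $X_i$ acts as $s_i(1-s_i)\partial_i$ in the sense of distributions. So $\tilde v$ is smooth in each $K\in\mathcal K$.

**Lemma 11.** *For a smooth vector $v$, a measurable set $E\subset\bigcup_{K\in\mathcal K}K$, and $0\le j\le n$,*
$$\frac1{\alpha!}\|d^\alpha\partial^\alpha\partial_j\tilde v\|_{L^2(E,\mu_j)}\le C^{|\alpha|+1}\sum_{\gamma\le\alpha}\frac1{\gamma!}\|JX^\gamma v\|_{L^2(F(E))}.$$

*Proof.* Fix $y$. The point with coordinates $y_i+s_i(1-s_i)z_i$ is $\varphi_ty$, where
$$t_i=\log\frac{1+(1-s_i)z_i}{1-s_iz_i}.$$
By the chain rule, as Taylor series in $z$,
$$(\partial_j\tilde v)(\varphi_ty)=k_j\sum_\gamma\frac{t^\gamma}{\gamma!}\,\partial_j\widetilde{X^\gamma v}(y).$$
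Here $k_0=1$, and $k_j=e^{-t_j}(1-s_j+e^{t_j}s_j)^2$ for $j\ge1$.

The functions $t_i$ and $k_j$ are holomorphic and uniformly bounded for $|z|_\infty\le\frac12$. Since $t_i=0$ when $z_i=0$, only the terms with $\gamma\le\alpha$ contribute to the coefficient of $z^\alpha$. Estimate their contributions by Cauchy's inequality. Then use $d_i\le2s_i(1-s_i)$ and (2). ∎

Let $\Omega_\delta$ be the image under $F$ of the part of $\bigcup_{K\in\mathcal K}K$ where $d_*<\delta$. The Jacobian of $F$ is bounded, so $|\Omega_\delta|\le C\delta$. Proposition 5 gives
$$\|u\|_{H^1(\Omega_\delta)}\le\varepsilon+C\delta^{1/2}\varepsilon^{-M}.$$
Taking $\varepsilon$ to be a small power of $\delta$, we obtain $\|u\|_{H^1(\Omega_\delta)}\le C\delta^{4\eta}$ for some $\eta>0$. Since $\Phi_t(\Omega_\delta)\subset\Omega_{C\delta}$, the same bound holds for $U(t)$ when $t$ is small and real.

Let $t'\in\mathbb R^n$ be small and let $e$ be a real unit vector. By Proposition 4, the function
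$$\zeta\mapsto\log\|U(t'+\zeta e)\|_{H^1(\Omega_\delta)}$$
is subharmonic and uniformly bounded above on a fixed upper half-disc. On the diameter it is at most $C+4\eta\log\delta$. Near the centre, the diameter has harmonic measure at least $\frac12$.

Therefore $\|U(t)\|_{H^1(\Omega_\delta)}\le C\delta^{2\eta}$ on a complex neighbourhood of $0$ independent of $\delta$. Cauchy's estimates give
$$\|X^\gamma u\|_{H^1(\Omega_\delta)}\le C^{|\gamma|+1}\gamma!\,\delta^{2\eta}.$$
Apply Lemma 11 on the sets $\{\delta/2\le d_*<\delta\}$ and sum over dyadic $\delta\le1$. This proves (3) and completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Put $\delta=2^{-L}$; we may assume that $L$ is large. In both partitions, the first two intervals are $[0,\delta]$ and $[\delta,2\delta]$. An interval is *inner* if it lies in $[2\delta,1-2\delta]$. An element is inner if all its factors are. Up to null sets, the other elements cover $\Omega_{2\delta}$.

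### 7.1. A conforming interpolant

Ordinary nodal interpolation can have infinite energy at a cusp, so we modify it at the ends. For $g\in C[0,1]$, define $\pi g$ as follows.

* On inner intervals, use interpolation of degree $p$ at the Chebyshev–Lobatto points.
* On $[0,\delta]$, use the constant $g(0)$.
* On $[\delta,2\delta]$, use the affine function with end values $g(0)$ and $g(2\delta)$.
* Proceed symmetrically near $1$.

Then $\pi g$ is continuous, and $\pi$ preserves constants and the values at $0$ and $1$.

Write $\pi g(s)=\sum_\nu\ell_\nu(s)g(\nu)$. The Lebesgue constant bound and Markov's inequality give
$$\sum_\nu|\ell_\nu(s)|\le Cp,\qquad\|(\pi g)'\|_\infty\le Cp^3\|g'\|_\infty.\tag{9}$$
These bounds also hold on each inner interval separately. A node $\nu$ with $\ell_\nu(s)\ne0$ is of one of two kinds. Either it is $0$ or $1$ and lies within $2\delta$ of $s$, or it equals $\varphi_ts$ with $|t|\le2$.

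For $v\in W^{1,\infty}(\Omega)$, the function $\tilde v$ is Lipschitz on each $K\in\mathcal K$. Let $v_K$ be its extension to $\overline K$. With $\Pi=\pi^{\otimes n}$, define $\mathcal Iv$ on $F(K)$ by $(\mathcal Iv)\circ F=\Pi v_K$.

Let $S$ be the closure of the union of the images of all faces of rank at most $n-3$. It is compact, definable and $\Phi_t$-invariant, and $\dim S\le n-3$.

**Lemma 12.** *There is $M_1$ with the following property. Let $\rho$ be small and $\delta\le\rho^{M_1}$. If $v\in V\cap W^{1,\infty}(\Omega)$ vanishes where $\rho_S<\rho$, then $\mathcal Iv\in V_{L,p}$ and*
$$\|\mathcal Iv\|_{W^{1,\infty}}\le Cp^{n+2}\|v\|_{W^{1,\infty}}.$$

*Proof.* Normalize $\|v\|_{W^{1,\infty}}=1$. The bound on $|\mathcal Iv|$ follows from (9).

*The gradient bound.* Fix $y\in K$ and $j\ge1$. By Lemma 1(c), it suffices to show that $|\partial_j\Pi v_K(y)|\le Cp^{n+2}\omega_j(y)$.

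Consider the lines in direction $j$ whose other coordinates are nodes $\nu_i$ with $\ell_{\nu_i}(s_i)\ne0$. On the line through such a point $\nu\in\overline K$, the Lipschitz constant of $v_K$ is at most $C\omega_j(\nu)$. By (9), it is enough to prove
$$\omega_j(\nu)\le C\omega_j(y)\tag{10}$$
whenever $\omega_j(\nu)>0$ and $v_K$ is not identically zero on the line. Choose $\nu$ on the line with $v_K(\nu)\ne0$. Then $\rho_S(F(\nu))\ge\rho$.

If none of $\nu_1,\dots,\nu_{j-1}$ is an integer, then (10) holds because $\omega_j$ is moderate.

Otherwise let $\sigma$ be the face containing $\nu$, so that $\omega_j>0$ on $\sigma$. A zero of $\omega_j$ in $\overline\sigma$ must have a further integer coordinate among its first $j-1$. At such a point at least three coordinates are not free: two of the first $j-1$, and the $j$-th. Its image therefore lies in $S$.

The Łojasiewicz inequality on $\overline\sigma$ now gives
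$$\omega_j(\nu)\ge c\,\rho_S(F(\nu))^M\ge c\rho^M.$$
Let $\nu^*$ be obtained from $\nu$ by replacing each integer coordinate $\nu_i$, $i<j$, by $y_i$. Then $|\nu^*-\nu|\le C\delta$. If $M_1$ is large, Hölder continuity gives $\omega_j(\nu)\le2\omega_j(\nu^*)$. Moderateness gives $\omega_j(\nu^*)\le C\omega_j(y)$. This proves (10).

*Continuity.* Let $x\in\Omega$. In the fibre $F^{-1}(x)$, let the free coordinates run through their open unit intervals. By Lemma 1, this gives a box which $F$ maps onto the orbit of $x$, and hence into $\Omega$. On this box, $\tilde v$ is a function $g$ of the free coordinates alone.

Suppose that $y\in\overline K$ and $F(y)=x$. The face of $y$ lies in this box, and $v_K=g$ on it. Since $\pi$ preserves constants and end values, $\Pi v_K(y)$ is the tensor interpolant of $g$ at the free coordinates of $y$. So it depends only on $x$.

By compactness of the closed cubes, $\mathcal Iv$ is continuous on $\Omega$. With the gradient bound, this gives $\mathcal Iv\in W^{1,\infty}(\Omega)$.

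*The boundary condition.* Let $Z$ be the closure of the union of the images of the faces of rank at most $n-2$. Suppose that $y\in\overline K$ and $F(y)\in D\setminus Z$. Then the face $\sigma$ of $y$ is a facet of $K$ of rank $n-1$, and $F(\sigma)\subset D$.

All widths of $K$ are positive on $\sigma$. For the normal direction $j$, this is because $\omega_j$ does not depend on $y_j$. By (2), the local trace on $\sigma$ is therefore continuous on $H^1(\Omega)$, so it vanishes on $V$. Hence $v_K=0$ on $\overline\sigma$, and $\Pi v_K(y)=0$.

Thus $\mathcal Iv$ tends to zero at every point of $D\setminus Z$. Lemma 6 gives $\mathcal Iv\in V$. ∎

### 7.2. Reduction to the inner elements

On an inner element $R$, the operator $\Pi$ is local. It is therefore defined for smooth vectors, and in particular for $u$. Each $\mu_j$ and each $d_i$ is comparable to a constant on $R$, and the $i$-th side of $R$ is at most $d_i$.

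By (9), for $0\le j\le n$,
$$\|\partial_j\Pi g\|_{L^\infty(R)}\le Cp^{n+2}\|\partial_jg\|_{L^\infty(R)}.\tag{11}$$
Write $\|\cdot\|_{\rm in}$ for the $H^1$ norm over the images of the inner elements. Rescale $R$ to the unit cube, use the embedding $H^n\subset L^\infty$, sum over $R$, and apply Lemma 11. For every smooth vector $g$, this gives
$$\|\mathcal Ig\|_{\rm in}\le Cp^{n+2}\sum_{|\gamma|\le n}\|X^\gamma g\|.\tag{12}$$

Let $w$ be given by Proposition 5, for the set $S$ and the tolerance $\varepsilon^{n+1}$. Let $k_\varepsilon$ be a standard mollifier on $\mathbb R^n$, and average over the group:
$$v=\int k_\varepsilon(t)\,w\circ\Phi_t\,dt.$$
The integrand is bounded and weakly continuous in $V$, so $v$ is a smooth vector in $V$. We have
$$u-v=\int k_\varepsilon(t)\big(u-U(t)\big)\,dt+\int k_\varepsilon(t)\,(u-w)\circ\Phi_t\,dt.$$
Use Proposition 4 on the first integral, and put the derivatives on $k_\varepsilon$ in the second. This gives
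$$\|X^\gamma(u-v)\|\le C\varepsilon\qquad(|\gamma|\le n).$$

Also $\|v\|_{W^{1,\infty}}\le\varepsilon^{-M}$. The map $(\lambda,x)\mapsto\Phi_{\log\lambda}(x)$ is continuous and definable, so the $\Phi_t$ with $|t|_\infty\le1$ are uniformly Hölder. They preserve $S$. After increasing $M$, it follows that $v=0$ where $\rho_S<\varepsilon^M$.

Take $\varepsilon=\delta^\theta$, with $\theta$ so small that Lemma 12 applies to $v$ and $\delta^{1/2}\varepsilon^{-M}\le\varepsilon$. Since $|\Omega_{2\delta}|\le C\delta$,
$$\|u-\mathcal Iv\|_{H^1(\Omega_{2\delta})}\le\|u-v\|+C\delta^{1/2}\|v-\mathcal Iv\|_{W^{1,\infty}}\le Cp^{n+2}\varepsilon.$$
On the inner elements, write $u-\mathcal Iv=(u-\mathcal Iu)+\mathcal I(u-v)$ and use (12). Céa's lemma then yields
$$\|u-u_{L,p}\|\le C\|u-\mathcal Iu\|_{\rm in}+Cp^{n+2}2^{-\theta L}.\tag{13}$$

### 7.3. The two rates

A polynomial of total degree less than $p$ is the $\partial_j$-derivative of a polynomial that $\Pi$ reproduces on $R$. So (11) implies
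$$\|\partial_j(\tilde u-\Pi\tilde u)\|_{L^\infty(R)}\le Cp^{n+2}\inf_{\deg P<p}\|\partial_j\tilde u-P\|_{L^\infty(R)}.\tag{14}$$

**Graded partition, fixed $p$.** Let $h_R\le1$ be the largest ratio of a side of $R$ to the distance of that side from the integers. If the maximum occurs in the $l$-th dyadic layer, then $h_R\le l^2/L$, and $d_*\le2^{-l}$ on $R$. Hence $h_R^p\le C_pL^{-p}d_*^{-\eta}$ on $R$.

Apply the Bramble–Hilbert lemma and the Sobolev embedding to (14) on the rescaled element. This gives
$$\|\partial_j(\tilde u-\Pi\tilde u)\|_{L^2(R,\mu_j)}\le C_ph_R^p\sum_{p\le|\alpha|\le p+n}\|d^\alpha\partial^\alpha\partial_j\tilde u\|_{L^2(R,\mu_j)}.$$
Square, sum over $R$ and $j$, and use (3). We obtain $\|u-\mathcal Iu\|_{\rm in}\le C_pL^{-p}$. By (13), the Galerkin error is $O(L^{-p})$. Since $N\le C_pL^n$, part 1 follows.

**Geometric partition, $p=L$.** Put
$$B_{R,j}^2=\sum_\alpha\big(C_1^{|\alpha|}\alpha!\big)^{-2}\,\|d^\alpha\partial^\alpha\partial_j\tilde u\|^2_{L^2(R,\mu_j)}.$$
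For a large fixed $C_1$, estimate (3) gives $\sum_{R,j}B_{R,j}^2\le C$, uniformly in $L$.

Let $g$ be the function $(\int_R\mu_j)^{1/2}\,\partial_j\tilde u$, transferred affinely to the unit cube. Then $\|\partial^\alpha g\|_{L^2}\le CB_{R,j}C_1^{|\alpha|}\alpha!$ for all $\alpha$. By the Sobolev embedding, $g$ extends holomorphically to a fixed complex neighbourhood of the closed cube, where it is bounded by $CB_{R,j}$.

Truncating its Chebyshev expansion to total degree less than $p$ leaves a uniform error of at most $CB_{R,j}e^{-cp}$. By (14),
$$\|u-\mathcal Iu\|_{\rm in}\le Cp^{n+2}e^{-cp}.$$
By (13), the Galerkin error decays exponentially in $p$. Since $N\le Cp^{2n}$, part 2 follows. ∎
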